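\documentclass[a4paper]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[shortlabels]{enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}[theorem]{Claim}
\newtheorem{cruc}[theorem]{Crucial Claim}
\newtheorem{conclusion}[theorem]{Conclusion}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{remark}
\newtheorem{notation}[theorem]{Notation}
\newcommand{\rest}{{\restriction}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\cf}{\operatorname{cf}}
\newcommand{\OCA}{\mathrm{OCA}_{\mathrm{ARS}}}
\newcommand{\BA}{\mathrm{BA}}
\newcommand{\bbI}{\mathbb I}
\newcommand{\bbS}{\mathbb S}
\newcommand{\bfQ}{\mathbf Q}
\newcommand{\cH}{\mathscr H}
\newcommand{\cM}{\mathscr M}
\newcommand{\cS}{\mathscr S}
\newcommand{\cX}{\mathscr X}

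\title[Open colourings and the continuum]{Consistency of open colouring and
Baumgartner's axiom with every possible continuum, without large cardinals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
The published models of the Abraham--Rubin--Shelah open colouring axiom $\OCA$
have $2^{\aleph_0}\le\aleph_3$.

We prove $\mathrm{CON}(\OCA+\BA+2^{\aleph_0}=\kappa)$ for every $\kappa$ of
cofinality $>\aleph_1$, where $\BA$ is Baumgartner's axiom. No other value is
possible, and only the consistency of ZFC is assumed. The main tool is a ZFC
partition theorem of Halpern--L\"auchli type over an arbitrary well-founded
lattice of sets.
\end{abstract}
\maketitle
\setcounter{section}{-1}

\section{Introduction}

Abraham, Rubin and Shelah \cite{ARS} introduced the axiom $\OCA$ and asked
whether it decides the value of the continuum. They proved that together with
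Martin's axiom it implies $2^{\aleph_0}=\aleph_2$. Moore \cite{Mo} proved the same
with Todorcevic's open colouring axiom \cite{To} in place of Martin's axiom.
Gilton and Neeman \cite{GN} obtained a model of $\OCA+2^{\aleph_0}=\aleph_3$, and we
know of no larger value in the literature. Baumgartner's axiom \cite{Ba} by itself
is known to allow a large continuum \cite{ARS}.

We determine all the possible values. Here is the first new case; the axioms are
recalled in \ref{axioms}.

\begin{theorem}\label{first}
Assume GCH. Then some forcing preserves all cofinalities and forces
$\OCA+\BA+2^{\aleph_0}=\aleph_4$. The same holds with $\aleph_{\omega+1}$ in place
of $\aleph_4$.
\end{theorem}

\begin{proof}
Apply Theorem \ref{main}. Below $\aleph_{\omega_1}$ its assumption on squares is
vacuous.
\end{proof}

\begin{theorem}\label{main}
Assume GCH, $\cf(\kappa)>\aleph_1$, and $\square_\mu$ for every singular
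$\mu<\kappa$ of cofinality $\aleph_1$. Then some forcing preserves all cofinalities
and forces $\OCA+\BA+2^{\aleph_0}=\kappa$.
\end{theorem}

\begin{proof}
By Fact \ref{traces}, Hypothesis \ref{hyp} holds, so Conclusion \ref{concl}
applies.
\end{proof}

In $\mathbf L$ the assumptions hold for every $\kappa$ of cofinality $>\aleph_1$.
This restriction on $\kappa$ is necessary, by a known diagonalization (compare
\cite{BS}).

\begin{observation}
$\OCA$ implies $\cf(2^{\aleph_0})>\aleph_1$.
\end{observation}

\begin{proof}
Otherwise the set of monotone maps $[0,1]\to[0,1]$ is an increasing union of sets
$F_\alpha$, $\alpha<\omega_1$, each of size $<2^{\aleph_0}$. In $[0,1]$ choose
distinct $x_\alpha$ and distinct $y_\alpha\notin\{g(x_\alpha):g\in F_\alpha\}$.
Colour two of the points $(x_\alpha,y_\alpha)$ by the sign of the slope between
them. A homogeneous set lies on the graph of a monotone map, so it is countable.
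\end{proof}

\begin{definition}\label{axioms}
(1) $\OCA$ says: if $X$ is a second countable Hausdorff space of size $\aleph_1$,
and finitely many symmetric open sets cover $X^2$ minus the diagonal, then $X$ is
a countable union of homogeneous sets. A set is \emph{homogeneous} if all its pairs
of distinct points lie in one member of the cover.

(2) $\BA$ says: any two sets of reals which meet every non-empty open interval in
exactly $\aleph_1$ points are order isomorphic.
\end{definition}

Our construction has features in common with Shelah's paper \cite{Sh} on square bracket relations.
There each step of a ccc iteration is tied to a family of elementary submodels with
controlled intersections. The colours are fixed before the step is taken, by
finding a condition above which they stay available in all the relevant copies
\cite[1.8]{Sh}. The chain condition is proved for the whole iteration by
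amalgamating isomorphic conditions, and a ZFC partition theorem makes large
cardinals unnecessary. Here the intersections form a well-founded
lattice (\ref{lattice}), the colours are fixed in \ref{crucial}, and
the partition theorem is Theorem \ref{partition}. As in
\cite[1.4]{Sh}, the iteration is chosen by a preliminary forcing.

Preassigning colours, and the closed set arguments in \ref{good} and \ref{twins},
go back to \cite{AS} and \cite{ARS}. That the names of the preassignments should be
symmetric is due to \cite{GN}. Our powers are a variant of their partition
products, in which the overlaps are essentially initial segments. The new point is
Theorem \ref{partition}, which allows the overlaps that a larger continuum
requires. Its proof adapts the exchange of quantifiers in \cite{HL}. At $\aleph_3$,
\cite{GN} also obtain a forcing axiom for Knaster posets of size $\aleph_1$; we do
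not treat that here.

\subsection{Preliminaries}

\begin{notation}
(1) In a forcing notion, $p\le q$ means that $q$ is stronger.

(2) $\bbI=[0,1]$. Open and closed subsets of $\bbI^n$ are given by codes and are
reinterpreted in extensions.

(3) For a function $y$, $y\rest B$ is its restriction to $\dom(y)\cap B$.
\end{notation}

\begin{definition}\label{labels}
(1) A \emph{lattice on $A$} is a family $L$ of subsets of $A$ which contains
$\emptyset$ and $A$ and is closed under $\cup$ and $\cap$. It is
\emph{well-founded} if it has no infinite strictly decreasing sequence.

(2) An \emph{$L$-pattern} is a function $O:K^2\to L$, with $K=K_O$ non-empty and
hereditarily finite, such that for each $u\in A$ the relation ``$u\in O(k,l)$'' is
an equivalence relation on $K$. We write $O\rest K'$ for its restriction to
$(K')^2$.

(3) Let $\Lambda$ be a set of functions with domains in $L$ and values in a fixed
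partial order. Write $r\le b$ if $\dom(r)\subseteq\dom(b)$ and $r(u)\le b(u)$ for
$u\in\dom(r)$. For $Y\subseteq\Lambda$ let $Y_B=\{y\in Y:\dom(y)=B\}$. We call
$\Lambda$ a \emph{label system} when:
\begin{enumerate}[(a)]
\item $\Lambda_A\ne\emptyset$, and $\Lambda$ is closed under restriction to members
of $L$;
\item if $b,r\in\Lambda$ and $r\rest\dom(b)\le b$, then
$b\cup\big(r\rest(A\setminus\dom(b))\big)\in\Lambda$.
\end{enumerate}

(4) An \emph{$O$-array} is a sequence $\langle r_k:k\in K_O\rangle$ from
$\Lambda_A$ with $r_k\rest O(k,l)=r_l\rest O(k,l)$ for all $k,l$. Arrays with the
same pattern are compared term by term.
\end{definition}

\begin{theorem}\label{partition}
Let $\Lambda$ be a label system over a well-founded lattice $L$ on $A$, and let
$\Gamma:\Lambda_A\to2$. Then there are $q\in\Lambda_A$ and $\iota<2$ such that, for
every $L$-pattern $O$, above every $O$-array with all terms $\ge q$ there is an
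$O$-array on which $\Gamma$ is constantly $\iota$.
\end{theorem}

The proof is in \S2, which does not depend on \S1.

\begin{definition}
A \emph{request} is a pair $(x,U)$ with $x\in\bbI$ and $U\subseteq\bbI^2$ open. A
\emph{twin} of a sequence $\langle(x_i,U_i):i<n\rangle$ of requests is a point
$\bar v\in\bbI^n$ with $(v_i,x_i)\in U_i$ for all $i$. The twins form an open set.
For countable $N\prec\cH(\chi)$, the sequence is \emph{$N$-good} if every closed
$C\in N$ with $\bar x\in C\subseteq\bbI^n$ contains a twin.
\end{definition}

\begin{observation}\label{good}
Let $\sigma=\langle(x_i,U_i):i<n\rangle$ be $N$-good.
\begin{enumerate}[(1)]
\item Every finite sequence of terms of $\sigma$ is $N$-good.
\item If each $U_i\in N$, then $\langle(x_i,U_i^{-1}):i<n\rangle$ is $N$-good.
\item Suppose $X\in N$, $X\subseteq\bbI$ and $y\in X\setminus N$. Suppose the open
sets $U^0,U^1$ cover $\{(w,y):w\in X\setminus\{y\}\}$. Then
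$\sigma^\frown\langle(y,U^\iota)\rangle$ is $N$-good for some $\iota<2$.
\item If $N\subseteq N'$, $\bar x\in N'$ and $\tau$ is $N'$-good, then
$\sigma^\frown\tau$ is $N$-good.
\end{enumerate}
\end{observation}

\begin{proof}
(1) Pull closed sets back along the map which reindexes the coordinates.

(2) Let $C\in N$ be closed with $\bar x\in C$. Let $D$ consist of those
$\bar u\in C$ for which no $\bar v\in C$ has $(u_i,v_i)\in U_i$ for all $i$. Then
$D\in N$ is closed, and it contains no twin of $\sigma$. So $\bar x\notin D$, as
required.

(3) Otherwise let $C_\iota\in N$ witness the failure for $\iota$, and let
$C=C_0\cap C_1$. Let $Y$ be the set of $\bar u$ such that, for every neighbourhood
$B$ of $\bar u$, the set $\{w\in X:(\exists\bar v\in B)\,(\bar v,w)\in C\}$ is
uncountable. Then $Y\in N$ is closed, and $\bar x\in Y$ because $y\notin N$. So $Y$
contains a twin of $\sigma$. Hence there are a twin $\bar v$ of $\sigma$ and
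$w\in X\setminus\{y\}$ with $(\bar v,w)\in C$. Now $(w,y)\in U^\iota$ for some
$\iota$, contrary to the choice of $C_\iota$.

(4) Let $C\in N$ be closed and contain the point of $\sigma^\frown\tau$. Its section
at $\bar x$ is in $N'$, so it meets a closed rational box $B$ consisting of twins of
$\tau$. The set $\{\bar u:(\exists\bar w\in B)\,(\bar u,\bar w)\in C\}$ is closed,
is in $N$ and contains $\bar x$. So it contains a twin of $\sigma$.
\end{proof}

\section{The forcing}

We shall force with approximations of size $\aleph_1$ to a ccc forcing of size
$\kappa$. Each approximation has to stay ccc when finitely many copies of it are
glued together, and this is what restricts the choice of colours.

\begin{hypothesis}\label{hyp}\
\begin{enumerate}[(a)]
\item $2^{\aleph_0}=\aleph_1$ and $2^{\aleph_1}=\aleph_2\le\kappa=\kappa^{\aleph_1}$.
\item $\theta=(2^\kappa)^+$, $<^*$ well-orders $\cH(\theta)$, and $\cM$ is the set
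of all $M\prec(\cH(\theta),\in,<^*)$ which contain $\kappa$ and are closed under
$\omega_1$-sequences.
\item For each $A\in[\kappa]^{\le\aleph_1}$, the set $\{A\cap M:M\in\cM\}$ has size
$\le\aleph_1$.
\end{enumerate}
\end{hypothesis}

Note that $\cM$ is closed under intersections and contains $\cH(\theta)$. Each
$M\in\cM$ includes $\cH(\aleph_2)$, and a set of size $\le\aleph_1$ belongs to $M$
iff it is included in $M$.

\begin{definition}
(1) Let $m$ be the $<^*$-least function on $\kappa$ with the following properties,
where $A\subseteq\kappa$ is called \emph{$m$-closed} if $m(t)\subseteq A$ for all
$t\in A$:
\begin{enumerate}[(a)]
\item $m(t)$ is an $m$-closed subset of $t$ of size $\le\aleph_1$;
\item each $m$-closed set of size $\le\aleph_1$ equals $m(t)$ for $\kappa$ many $t$.
\end{enumerate}
To see that there is one, split $\kappa$ into sets $T_A$ of size $\kappa$, for
$A\in[\kappa]^{\le\aleph_1}$. By recursion on $t\in T_A$, put $m(t)=A$ if
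$A\subseteq t$ is $m$-closed, and $m(t)=\emptyset$ otherwise.

(2) For $m$-closed $A$ of size $\le\aleph_1$, let $L(A)$ be the set of finite unions
of sets $A\cap M$ with $M\in\cM$, the empty union included.
\end{definition}

\begin{claim}\label{lattice}
$L(A)$ is a well-founded lattice on $A$ of size $\le\aleph_1$, and its members are
$m$-closed. If $B\subseteq A$ is $m$-closed, then $L(B)=\{B\cap D:D\in L(A)\}$.
\end{claim}

\begin{proof}
Each $M\in\cM$ contains $m$, so only well-foundedness needs an argument. We use the
trick of \cite{EH}. Suppose $D_0\supsetneq D_1\supsetneq\cdots$ in $L(A)$, and pick
$a_n\in D_n\setminus D_{n+1}$. Fix a non-principal ultrafilter on $\omega$. Choose
$M_n\in\cM$ with $A\cap M_n\subseteq D_{n+1}$ and $a_j\in M_n$ for almost all $j$.
Then choose $n_0<n_1<\cdots$ with $a_{n_j}\in M_{n_i}$ whenever $i<j$.

Let $Z$ be the $<^*$-least set which differs finitely from $\{a_{n_j}:j<\omega\}$.
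Then $Z\in M_{n_i}$, so $Z\subseteq M_{n_i}$, for every $i$. For large $i$ we have
$a_{n_i}\in Z$, hence $a_{n_i}\in D_{n_i+1}$, a contradiction.
\end{proof}

\begin{definition}\label{scheme}
For finite $p\subseteq\kappa\times\omega_1\times\omega_1$ let
$p(t)=\{(\alpha,\beta):(t,\alpha,\beta)\in p\}$ and
$p\rest B=p\cap(B\times\omega_1\times\omega_1)$.

(1) A \emph{scheme} is a pair $(A,P)$ such that:
\begin{enumerate}[(a)]
\item $A$ is $m$-closed and $|A|\le\aleph_1$;
\item $P$ is a non-empty family of finite subsets of
$A\times\omega_1\times\omega_1$, ordered by inclusion;
\item if $p\in P$ and $B$ is $m$-closed, then $p\rest B\in P$, and $p\cup q\in P$
whenever $q\in P$ and $p\rest B\subseteq q=q\rest B$.
\end{enumerate}

(2) For an $L(A)$-pattern $O$, the \emph{power} $P^O$ is the set of
$\langle r_k:k\in K_O\rangle$ from $P$ with $r_k\rest O(k,l)=r_l\rest O(k,l)$ for
all $k,l$. It is ordered term by term.

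(3) $\bfQ$ is the set of schemes all of whose powers are ccc. In particular, $P$ is
then ccc. We put $(A,P)\le(A',P')$ iff $A\subseteq A'$ and
$P=\{p\in P':p=p\rest A\}$.
\end{definition}

By clause (c), $(A,P)\le(A',P')$ implies that $P$ is a complete suborder of $P'$,
and likewise for the corresponding powers.

\begin{claim}\label{basic}
Let $(A,P)\in\bfQ$.
\begin{enumerate}[(1)]
\item If $O$ is an $L(A)$-pattern, $\emptyset\ne K'\subseteq K_O$, $\bar r\in P^O$
and $\bar r\rest K'\le\bar s\in P^{O\rest K'}$, then there is $\bar r'\ge\bar r$
with $\bar r'\rest K'=\bar s$. So a generic $G\subseteq P^O$ induces generics
$G\rest K'$ for $P^{O\rest K'}$ and $G_k$ for $P$.

\item Let $\dot Q$ name a family of finite subsets of $\omega_1\times\omega_1$ which
contains $\emptyset$, ordered by inclusion. Suppose $\dot Q$ is \emph{admissible},
meaning that each power $P^O$ forces $\prod_{k\in K_O}\dot Q[G_k]$ to be ccc. Let
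$m(t)=A$ and
\[
P'=\{p\cup(\{t\}\times h):p\in P,\ p\Vdash h\in\dot Q\}.
\]
Then $(A,P)\le(A\cup\{t\},P')\in\bfQ$, and $P'$ is dense in $P*\dot Q$.

\item Let $(A',P')\in\bfQ$ and $R=A\cap A'\in L(A)$. Suppose a bijection
$\varphi:A\to A'$ is the identity on $R$ and carries $L(A)$ onto $L(A')$ and $P$
onto $P'$. Then $(A,P)$ and $(A',P')$ are compatible in $\bfQ$.
\end{enumerate}
\end{claim}

\begin{proof}
(1) By \ref{scheme}(1)(c), if $B,B'$ are $m$-closed and $p\rest B,p\rest B'\in P$,
then $p\rest(B\cup B')\in P$. For $l\in K_O$ let
$b_l=\bigcup_{k\in K'}s_k\rest O(k,l)$. The pieces agree on overlaps, because
$O(k,l)\cap O(k',l)\subseteq O(k,k')$. So $b_l\in P$, and it extends the restriction
of $r_l$ to $\bigcup_{k\in K'}O(k,l)$. Put $r'_l=r_l\cup b_l$.

(2) An $m$-closed set which contains $t$ includes $A$. Hence $(A\cup\{t\},P')$ is a
scheme. Let $O$ be an $L(A\cup\{t\})$-pattern, and let $O'(k,l)=O(k,l)\cap A$. Let
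$K'$ choose one index from each class of the relation ``$t\in O(k,l)$''. Equivalent
indices carry identical conditions. So by (1), $(P')^O$ is isomorphic to a dense
subset of $P^{O'}*\prod_{k\in K'}\dot Q[G_k]$, which is ccc.

(3) Let $P^*$ consist of the $p=p\rest(A\cup A')$ with $p\rest A\in P$ and
$p\rest A'\in P'$. Then $(A\cup A',P^*)$ is a scheme extending both. Given an
$L(A\cup A')$-pattern $O$, define an $L(A)$-pattern $O'$ on $K_O\times2$ by
\[
O'((k,i),(l,j))=
\begin{cases}
O(k,l)\cap A& i=j=0,\\
\varphi^{-1}[O(k,l)\cap A']& i=j=1,\\
O(k,l)\cap R& i\neq j.
\end{cases}
\]
Splitting each term $p$ into $p\rest A$ and $\varphi^{-1}(p\rest A')$ gives
$(P^*)^O\cong P^{O'}$.
\end{proof}

\begin{claim}\label{prep}
In $\bfQ$ every increasing sequence of length $<\omega_2$ has an upper bound, and
$\bfQ$ satisfies the $\aleph_3$-cc.
\end{claim}

\begin{proof}
We show by induction on the limit length that the union of an increasing sequence
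is in $\bfQ$. We may assume that the sequence is continuous. The union is a scheme.
Each of its powers is the union of a continuous chain of ccc complete suborders, so
it is ccc, as for finite support iterations.

Suppose $\cX$ is an antichain of size $\aleph_3$. Take $M\in\cM$ of size $\aleph_2$
which contains $\cX$ and the map $A\mapsto L(A)$. Take $(A,P)\in\cX\setminus M$ and
let $R=A\cap M$, so $R\in M\cap L(A)$. The image of $(A,R,L(A),P)$ under the
transitive collapse of $A$ lies in $\cH(\aleph_2)\subseteq M$. By elementarity there
is $(A',P')\in\cX\cap M$ with $R\subseteq A'$ such that $(A',R,L(A'),P')$ has the
same collapse. As $A'\subseteq M$, we have $A\cap A'=R$. The order isomorphism
$A\to A'$ is as in \ref{basic}(3), a contradiction.
\end{proof}

\begin{definition}\label{problem}
(1) A \emph{problem} over $(A,P)\in\bfQ$ consists of $P$-names $\dot x_\alpha$
($\alpha<\omega_1$), $\dot U_0$ and $\dot U_1$. It must be forced that the
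$x_\alpha$ are distinct points of $\bbI$, that $U_0,U_1\subseteq\bbI^2$ are open and
miss the diagonal, and that $(x_\alpha,x_\beta)\in U_0\cup U_1$ for
$\alpha\ne\beta$. In an extension by a power we write $x^k_\alpha$ and $U^k_\iota$
for the interpretations by $G_k$.

(2) Given a problem, fix a continuous $\in$-chain $\langle N_\xi:\xi<\omega_1\rangle$
of countable elementary submodels of a large $\cH(\chi)$, with $A$, $P$, $L(A)$ and
the problem in $N_0$. Let $\delta_\xi=N_\xi\cap\omega_1$ and
$I_\xi=[\delta_\xi,\delta_{\xi+1})$.

(3) Let $\cS\subseteq I_\xi\times P\times2$. In an extension by a power, $\cS$
\emph{approves} the requests $(x^k_\alpha,U^k_\iota)$ such that
$(\alpha,q,\iota)\in\cS$ for some $q\in G_k$. We call $\cS$ \emph{$\xi$-safe} if,
for every $L(A)$-pattern $O\in N_\xi$, the power $P^O$ forces that every finite
sequence of approved requests is $N_\xi[G]$-good.
\end{definition}

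For such $O$ we have $N_\xi[G]\cap\omega_1=\delta_\xi$, by the ccc. The empty set is
$\xi$-safe and safety has finite character, so every $\xi$-safe set extends to a
maximal one.

\begin{cruc}\label{crucial}
If $\cS$ is $\xi$-safe, $\alpha\in I_\xi$ and $p\in P$, then
$\cS\cup\{(\alpha,q,\iota)\}$ is $\xi$-safe for some $q\ge p$ and $\iota<2$.
\end{cruc}

\begin{proof}
Assume not. Let $L=L(A)\cap N_\xi$. This is a well-founded lattice on $A$, and the
$L$-patterns are exactly the $L(A)$-patterns which belong to $N_\xi$. Below,
``approved'' refers to $\cS$.

An \emph{$\iota$-obstruction} is a triple $(O,K',\bar r)$ such that $O$ is an
$L$-pattern, $\emptyset\ne K'\subseteq K_O$, and $\bar r\in P^O$ forces that some
finite sequence, made of approved requests and requests $(x^k_\alpha,U^k_\iota)$
with $k\in K'$, is not $N_\xi[G]$-good.

\smallskip\noindent
$(*)_1$ For all $q\ge p$ and $\iota<2$ there is an $\iota$-obstruction with
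$r_k\ge q$ for $k\in K'$.

[Why? Take $O$ and $G$ showing that $\cS\cup\{(\alpha,q,\iota)\}$ is not $\xi$-safe,
and let $K'=\{k:q\in G_k\}$. It is non-empty because $\cS$ is $\xi$-safe. Take a
strong enough $\bar r\in G$.]

\smallskip
Let $\Lambda$ consist of the functions $u\mapsto(r(u),g(u))$ on sets $B\in L$, where
$r\in P$, $p\rest B\le r=r\rest B$, and $g:B\to\omega^{<\omega}$ is arbitrary. Order
both coordinates by inclusion. By \ref{scheme}(1)(c), $\Lambda$ is a label system.
For $s\in\Lambda_A$, let $s^*\in P$ be its first component. We call the second
component its \emph{tag}.

Given an $\iota$-obstruction $(O,K',\bar r)$, call an $O\rest K'$-array $\bar s$
\emph{$\iota$-forbidden} if $s_k^*\ge r_k$ for $k\in K'$, and the tags of $s_k$ and
$s_l$ are incomparable at every $u\notin O(k,l)$. An array with the same pattern
above an $\iota$-forbidden one is again $\iota$-forbidden.

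\smallskip\noindent
$(*)_2$ For all $s\in\Lambda_A$ and $\iota<2$, some $\iota$-forbidden array has all
its terms $\ge s$.

[Why? Apply $(*)_1$ to $s^*$, and enumerate $K'$. Let $s_k^*=r_k$. To get the tag of
$s_k$ at $u$, append to the tag of $s$ at $u$ the position of the first $l\in K'$
with $u\in O(k,l)$.]

\smallskip\noindent
$(*)_3$ There is $\Gamma:\Lambda_A\to2$ which, for both $\iota$, is not constantly
$\iota$ on any $\iota$-forbidden array.

\smallskip
Together, $(*)_2$ and $(*)_3$ contradict Theorem \ref{partition}. So it remains to
prove $(*)_3$.

By compactness it suffices to handle finitely many arrays. For $j<n$ let
$\langle s_k:k\in K_j'\rangle$ be $\iota_j$-forbidden, with obstruction
$(O_j,K'_j,\langle r_k:k\in K_j\rangle)$. We may assume that the $K_j$ are disjoint.
Call the members of the $K'_j$ \emph{marked}. By \ref{basic}(1) we may assume that
$r_k=s_k^*$ for marked $k$.

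Let $K=\bigcup_jK_j$. For $u\in A$, let $\sim_u$ be the equivalence relation on $K$
generated by two kinds of steps:
\begin{enumerate}[(i)]
\item from $k$ to $l$, when $k,l\in K_j$ and $u\in O_j(k,l)$;
\item from $k$ to $l$, when both are marked and $s_k=s_l$.
\end{enumerate}
Let $O(k,l)=\{u:k\sim_ul\}$.

\smallskip\noindent
$(*)_4$ $O$ is an $L$-pattern, $\bar r=\langle r_k:k\in K\rangle\in P^O$, and
$O\rest K_j=O_j$.

[Why? $O(k,l)$ is a finite union of finite intersections of members of $L$. Both
kinds of steps preserve $r_k(u)$, so $\bar r\in P^O$. Now consider a chain of steps
from $k$ to $l$, both in $K_j$. If it has no marked index, it consists of steps of
$O_j$. Otherwise its first and last marked indices $k',l'$ lie in $K'_j$, and are
joined to $k$ and $l$ respectively by steps of $O_j$. Two consecutive marked indices
are joined by one step of kind (ii) or by steps of a single $O_i$. In both cases
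their labels agree at $u$. Hence $s_{k'}(u)=s_{l'}(u)$, and the tags give
$u\in O_j(k',l')$. So $u\in O_j(k,l)$.]

\smallskip
Let $G\subseteq P^O$ be generic with $\bar r\in G$. In $\mathbf V[G\rest K_j]$ fix a
sequence $\sigma_j$ as in the $j$-th obstruction. Since $\cS$ is $\xi$-safe, the
approved terms of all the $\sigma_j$ together form an $N_\xi[G]$-good sequence.

For each of the finitely many labels $s$ in our arrays, pick a marked $k$ with
$s_k=s$. By (ii), $G_k$ does not depend on this choice. We have
$x^k_\alpha\notin N_\xi[G]$, because $\alpha\ge\delta_\xi$. So by \ref{good}(3) we
can choose the values $\Gamma(s)$ one at a time, each time appending
$(x^k_\alpha,U^k_{\Gamma(s)})$ and keeping the sequence $N_\xi[G]$-good. This finite
function $\Gamma$ belongs to $\mathbf V$.

Suppose $\Gamma$ is constantly $\iota_j$ on the $j$-th array. By \ref{good}(1),
$\sigma_j$ is $N_\xi[G]$-good. Now $N_\xi[G\rest K_j]\subseteq N_\xi[G]$, and it is
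absolute whether a closed set meets an open set. So $\sigma_j$ is
$N_\xi[G\rest K_j]$-good in $\mathbf V[G\rest K_j]$, contrary to its choice.
\end{proof}

Suppose that for each $\xi$ we have chosen a maximal $\xi$-safe set $\cS_\xi$. By
\ref{crucial} and density, in an extension by $P$ every $\alpha\in I_\xi$ has some
$\iota$ with $(\alpha,q,\iota)\in\cS_\xi$ and $q$ in the generic filter. Let
$f(\alpha)$ be the least such $\iota$, and let $f(\alpha)=0$ for $\alpha<\delta_0$.
In an extension by a power we write $f^k$ for the interpretation by $G_k$.

\begin{claim}\label{twins}
Let $O$ be any $L(A)$-pattern and let $G\subseteq P^O$ be generic. In
$\mathbf V[G]$, if (A) then (B), where:
\begin{enumerate}[(A)]
\item $n\ge1$; for $i<n$ and $\nu<\omega_1$ we have $k_i\in K_O$,
$\alpha^\nu_i<\omega_1$ and $f^{k_i}(\alpha^\nu_i)=\iota_i$; and the ordinals
$\min_i\alpha_i^\nu$ are unbounded in $\omega_1$.
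\item For some $\mu\ne\nu$ we have
$(x^{k_i}_{\alpha^\mu_i},x^{k_i}_{\alpha^\nu_i})\in U^{k_i}_{\iota_i}$ for all $i<n$.
\end{enumerate}
\end{claim}

\begin{proof}
Let $\bar x^\nu=\langle x^{k_i}_{\alpha_i^\nu}:i<n\rangle$, and let $C$ be the
closure of the set of these points. There are at most $\aleph_1$ patterns, by
\ref{lattice}. By CH and the ccc, there are at most $\aleph_1$ nice $P^O$-names for
reals. So $O\in N_\zeta$ and $C\in N_\zeta[G]$ for some $\zeta$.

Fix $\nu$ with all $\alpha^\nu_i\ge\delta_\zeta$, and consider the requests
$(x^{k_i}_{\alpha^\nu_i},U^{k_i}_{\iota_i})$. For each $\xi\ge\zeta$, those with
$\alpha_i^\nu\in I_\xi$ form an $N_\xi[G]$-good sequence whose points lie in
$N_{\xi+1}[G]$. By \ref{good}(4) and \ref{good}(1), the whole sequence is
$N_\zeta[G]$-good. So $C$ contains a twin. The twins form an open set, so some
$\bar x^\mu$ is one. As the $U^k_\iota$ miss the diagonal, $\mu\ne\nu$.
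\end{proof}

\begin{claim}\label{steps}
Consider a problem over $(A,P)\in\bfQ$, and let $X=\{x_\alpha:\alpha<\omega_1\}$.
\begin{enumerate}[(1)]
\item Suppose $U_0$ and $U_1$ are forced to be symmetric. Then some admissible
$\dot Q$ forces that $X$ is a countable union of homogeneous sets.
\item Suppose $U_0=\{(v,x):v<x\}$ and $U_1=U_0^{-1}$. Suppose it is forced that $X$
avoids $0,\frac12,1$ and meets each non-empty open subinterval of $\bbI$ in an
uncountable set. Then some admissible $\dot Q$ forces that $X\cap(0,\frac12)$ and
$X\cap(\frac12,1)$ are order isomorphic.
\end{enumerate}
\end{claim}

\begin{proof}
(1) Take any maximal $\xi$-safe sets $\cS_\xi$. Let $Q$ consist of the finite
partial functions $h:\omega_1\setminus\delta_0\to\omega$ such that, if
$\alpha\ne\beta$ and $h(\alpha)=h(\beta)$, then $f(\alpha)=f(\beta)$ and
$(x_\alpha,x_\beta)\in U_{f(\alpha)}$. The generic function is total on
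$\omega_1\setminus\delta_0$, and its fibres are homogeneous. The points with
$\alpha<\delta_0$ are covered by singletons.

In an extension by $P^O$, take distinct $h^\nu\in\prod_kQ[G_k]$ for $\nu<\omega_1$,
and regard them as finite functions on $K_O\times\omega_1$. After thinning out:
\begin{enumerate}[(a)]
\item the domains form a $\Delta$-system, and the functions agree on its root;
\item the rest of $\dom(h^\nu)$ is $\{(k_i,\alpha_i^\nu):i<n\}$, where $n$, $k_i$,
$h^\nu(k_i,\alpha^\nu_i)$ and $\iota_i=f^{k_i}(\alpha_i^\nu)$ do not depend on $\nu$;
\item there are rational intervals $J_i\ni x^{k_i}_{\alpha_i^\nu}$, not depending on
$\nu$, such that $J_i\times J_j\subseteq U^{k_i}_{\iota_i}$ whenever $i\ne j$ have
the same index $k_i=k_j$ and the same $h^\nu$-value.
\end{enumerate}
If $\mu,\nu$ are as in \ref{twins}, then $h^\mu\cup h^\nu$ is a condition.

(2) List the triples $(p,J,\iota)$, with $p\in P$, $J\subseteq\bbI$ a non-empty open
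rational interval and $\iota<2$, as $(p_\xi,J_\xi,\iota_\xi)$ for $\xi<\omega_1$.
Arrange that $p_\xi\in N_\xi$ and that each triple appears uncountably often. By
elementarity of $N_{\xi+1}$ there are $\alpha\in I_\xi$ and $p'\ge p_\xi$ with
$p'\Vdash\dot x_\alpha\in J_\xi$. By \ref{crucial} there is $q\ge p'$ such that
$\{(\alpha,q,\iota)\}$ is $\xi$-safe for some $\iota$. By \ref{good}(2) this holds
for both $\iota$. Let $\cS_\xi$ be a maximal $\xi$-safe set containing
$(\alpha,q,\iota_\xi)$.

A sequence $\langle(x,U_0),(x,U_1)\rangle$ is never good, since the diagonal of
$\bbI^2$ contains no twin of it. So $q$ forces $f(\alpha)=\iota_\xi$. By density,
for all $J$ and $\iota$ there are uncountably many $\alpha$ with $x_\alpha\in J$ and
$f(\alpha)=\iota$. In the extension by $P$, split $\omega_1$ into countable blocks,
each of which contains such an $\alpha$ for every $J$ and $\iota$.

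Let $Q$ consist of the finite sets $h$ of pairs $(\alpha,\beta)$ such that:
\begin{enumerate}[(a)]
\item $x_\alpha<\frac12<x_\beta$, $f(\alpha)=f(\beta)$, and $\alpha,\beta$ lie in the
same block;
\item $\{(x_\alpha,x_\beta):(\alpha,\beta)\in h\}$ is a strictly increasing function.
\end{enumerate}
By the choice of the blocks, the generic function is the required isomorphism.

For admissibility, regard uncountably many distinct members of $\prod_kQ[G_k]$ as
finite sets of triples $(k,\alpha,\beta)$. Thin them out to a $\Delta$-system with
non-root triples $(k_i,\alpha_i^\nu,\beta_i^\nu)$, $i<n$, where $k_i$ and the value
of $f^{k_i}$ do not depend on $\nu$. Arrange also that, for each $k$, the non-root
points with index $k$ are separated by fixed disjoint rational intervals. Blocks are
countable, so only countably many triples have $\alpha$ or $\beta$ below a given
countable ordinal. Hence \ref{twins} applies to the $2n$ ordinals
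$\alpha_i^\nu,\beta_i^\nu$. It gives $\mu\ne\nu$ such that, for each $i$,
\[
x^{k_i}_{\alpha_i^\mu}-x^{k_i}_{\alpha_i^\nu}\quad\text{and}\quad
x^{k_i}_{\beta_i^\mu}-x^{k_i}_{\beta_i^\nu}
\]
are non-zero and have the same sign. So the union of the two conditions is a
condition.
\end{proof}

\begin{conclusion}\label{concl}
Let $H\subseteq\bfQ$ be generic and $P_H=\bigcup\{P:(A,P)\in H\}$. Then:
\begin{enumerate}[(a)]
\item $P_H$ is ccc in $\mathbf V[H]$, and $\bfQ*\dot P_H$ preserves all cofinalities;
\item $P_H$ forces $2^{\aleph_0}=\kappa$;
\item $P_H$ forces $\OCA$ and $\BA$.
\end{enumerate}
\end{conclusion}

\begin{proof}
(a) By \ref{prep}, $\bfQ$ preserves cofinalities and adds no $\omega_1$-sequences,
and any $\aleph_1$ members of $H$ have an upper bound in $H$. So any $\aleph_1$
members of $P_H$ lie in $P$ for a single $(A,P)\in H$, and $P_H$ is ccc. Each such
$P$ is a complete suborder of $P_H$.

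(b) We have $|P_H|\le\kappa=\kappa^{\aleph_0}$, so $2^{\aleph_0}\le\kappa$ is forced.
For each $m$-closed $A$ of size $\le\aleph_1$, list $\{t:m(t)=A\}$ without
repetitions as $\langle t(A,\gamma):\gamma<\kappa\rangle$. Cohen forcing is
admissible. So by \ref{basic}(2) and density, for each $\gamma$ some member of $H$ is
obtained by a Cohen step at a coordinate $t(A,\gamma)$. By \ref{scheme}(1)(c), a
condition of $P_H$ can be extended freely at any such coordinate. Hence these
$\kappa$ Cohen reals are distinct.

(c) By induction on the size of the cover, it suffices to prove $\OCA$ for two open
sets. A countable base gives an injection of the space into the Cantor set in
$\bbI$, under which each open set of pairs is the preimage of an open subset of
$\bbI^2$. So it suffices to treat sets as in \ref{steps}(1). Similarly, $\BA$ reduces
to \ref{steps}(2), by mapping the two sets into the two halves of $\bbI$.

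Take nice $P_H$-names which the trivial condition forces to be such an instance.
They involve at most $\aleph_1$ conditions. So they belong to $\mathbf V$, and they
form a problem over some $(A,P)\in H$ and over all its extensions. By \ref{steps} and
\ref{basic}(2), the schemes which solve this problem are dense above $(A,P)$. One of
them is in $H$, and its solution remains a solution in the final model.
\end{proof}

It remains to obtain Hypothesis \ref{hyp}. The argument follows the way Fuchino and
Soukup \cite{FS} use squares for the weak Freese--Nation property.

\begin{fact}\label{traces}
The assumptions of Theorem \ref{main} imply Hypothesis \ref{hyp}.
\end{fact}

\begin{proof}
Clause (a) follows from GCH. For clause (c) we prove, by induction on
$\mu\le\kappa$:

\smallskip\noindent
$(*)_\mu$ If $U\in\cH(\theta)$, $|U|=\mu$ and $A\in[U]^{\le\aleph_1}$, then
$\{A\cap M:U\in M\in\cM\}$ has size $\le\aleph_1$.

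\smallskip
Using the $<^*$-least bijection, we may assume $U=\mu$. If $\mu\le\aleph_1$, the
only trace is $A$. If $\mu>\cf(\mu)=\aleph_0$, let $\langle\mu_n:n<\omega\rangle$ be
the $<^*$-least cofinal sequence in $\mu$. A trace on $A$ is determined by the traces
on the sets $A\cap\mu_n$, and $\aleph_1^{\aleph_0}=\aleph_1$.

In the other cases it suffices to find $\mathscr V\subseteq[\mu]^{<\mu}$ of size
$\le\aleph_1$ such that, whenever $\mu\in M\in\cM$, the set $A\cap M$ is included in
some $V\in\mathscr V\cap M$. Indeed, $A\cap M$ is then a trace on $A\cap V$, and
$(*)_{|V|}$ applies. Recall that $A\cap M\in M$.

\smallskip\noindent
\underline{Case 1}: $\cf(\mu)>\aleph_1$. Take
$\mathscr V=\{\sup(B)+1:B\subseteq A\}$.

\smallskip\noindent
\underline{Case 2}: $\mu>\cf(\mu)=\aleph_1$. All choices below are $<^*$-least, so
the construction belongs to each $M\in\cM$ which contains $\mu$. Fix a
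$\square_\mu$-sequence $\langle C_\alpha\rangle$ and increasing infinite cardinals
$\mu_i$, $i<\omega_1$, with supremum $\mu$. By recursion on $\alpha<\mu^+$ choose
increasing families $\cX_\alpha\subseteq[\mu]^{<\mu}$ of size $\le\mu$, and sets
$V_{\alpha,i}\in[\mu]^{\le\mu_i}$, such that:
\begin{enumerate}[(a)]
\item each member of $\cX_\alpha$ is included in some $V_{\alpha,i}$;
\item if $\alpha$ is a limit and $|C_\alpha|<\mu$, then each
$W_{\alpha,i}=\bigcup_{\beta\in C_\alpha}V_{\beta,i}$ belongs to $\cX_{\alpha+1}$;
\item each $B\in[\mu]^{\le\aleph_1}$ belongs to some $\cX_\alpha$.
\end{enumerate}
For (a), list $\cX_\alpha$ in type $\le\mu$, and let $V_{\alpha,i}$ be the union of
those among the first $\mu_i$ sets which have size $\le\mu_i$. For (c), use
$\mu^{\aleph_1}=\mu^+$.

Let $\ell(B)$ be the least $\alpha$ such that $B$ is included in a member of
$\cX_\alpha$. We claim that $\ell$ takes at most $\aleph_1$ values on subsets of $A$.
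Then $\mathscr V=\{V_{\ell(B),i}:B\subseteq A,\ i<\omega_1\}$ is as required.

Otherwise let $\alpha$ be the supremum of the first $\omega_2$ values. As
$\cf(\alpha)=\aleph_2\ne\cf(\mu)$, we have $|C_\alpha|<\mu$. Each $B\subseteq A$ with
$\ell(B)<\alpha$ is included in some $W_{\alpha,i}$. Since
$|A\times\omega_1|<\cf(\alpha)$ and the square sequence coheres, there is a limit
point $\beta<\alpha$ of $C_\alpha$ with $A\cap W_{\alpha,i}\subseteq W_{\beta,i}$ for
all $i$. So all these $B$ have $\ell(B)\le\beta+1$, a contradiction.
\end{proof}

\section{The partition theorem}

We now prove Theorem \ref{partition}. Fix $A$, $L$ and $\Lambda$ as there.

\begin{definition}
(1) A set $w\in L$ is \emph{irreducible} if it is non-empty and is not the union of
two smaller members of $L$. By well-foundedness, each member of $L$ is a finite union
of irreducible sets. An irreducible set included in a finite union of members of $L$
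is included in one of them.

(2) A \emph{frame} is a finite set $W$ of irreducible sets such that the
intersection of any two members is a union of members. For $w\in W$ let
$w^-=\bigcup\{v\in W:v\subsetneq w\}$.

(3) A \emph{system on $D\in L$} is a non-empty $Y\subseteq\Lambda$, with all domains
included in $D$, which is closed under restriction to members of $L$ and under unions
of two members that agree on their common domain. For $C\in L$ let
$Y\rest C=\{y\in Y:\dom(y)\subseteq C\}$.

(4) A \emph{demand} is a pair $(R,r)$ with $r\in\Lambda$, $R\in L$ and
$R\subseteq\dom(r)$. It is \emph{on $C$} if $\dom(r)\subseteq C$, and \emph{over $C$}
if $\dom(r)\cap C\subseteq R$. A system $Y$ \emph{meets} it if each $b\in Y_R$ with
$b\ge r\rest R$ is a restriction of some $e\in Y_{\dom(r)}$ with $e\ge r$.

(5) If $Z$ is a system on $D$, $C\subseteq D$ and $Y\subseteq Z\rest C$ is a system,
let $Z[Y]=\{z\in Z:z\rest C\in Y\}$. This is a system on $D$.
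\end{definition}

\begin{claim}\label{frames}
Let $C\subseteq D$ be in $L$.
\begin{enumerate}[(1)]
\item Any finitely many members of $L$ included in $D$ are unions of members of a
single frame consisting of subsets of $D$.
\item Let $R$, $\dom(r)$ and $C$ be unions of members of a frame $W$. Then $(R,r)$
follows from the demands $(w^-,r\rest w)$ with $w\in W$, $w\subseteq\dom(r)$ and
$w\not\subseteq R$. Each of these is on $C$ or over $C$. If $(R,r)$ is over $C$, then
all of them have $w\not\subseteq C$.
\item For each finite set $\Delta$ of demands on $D$ there are finite sets $\Delta_1$
of demands on $C$, and $\Delta_2$ of demands on $D$ over $C$, such that $Z[Y]$ meets
$\Delta$ whenever $Y$ meets $\Delta_1$ and $Z$ meets $\Delta_2$.
\end{enumerate}
\end{claim}

\begin{proof}
(1) Fix a decomposition of each member of $L$ into irreducible sets, and start with
the components of the given sets. At each stage add the components of the
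intersections of incomparable pairs obtained so far. A set which is new at stage
$n+1$ is a proper subset of one which is new at stage $n$. By K\"onig's lemma and
well-foundedness, the process stops.

(2) Extend $b$ to these sets $w$ one at a time, in an order which extends inclusion.
When $w$ is reached, the current domain meets it exactly in $w^-$. If
$w\not\subseteq C$, then $w\cap C\subseteq w^-$, so the demand is over $C$. The last
assertion is immediate.

(3) $Z[Y]$ meets each demand on $C$ which $Y$ meets, and each demand over $C$ which
$Z$ meets. Now use (1) and (2).
\end{proof}

The induction removes one irreducible set at a time. What has been removed is kept
in a parameter, which may be thinned out.

\begin{definition}
A \emph{context} for $D\in L$ consists of a quasi-order $\bbS$, a filter $\mathscr F$
of subsets of $\bbS$, and systems $Y^s$ on $D$ for $s\in\bbS$, such that $Y^s=Y^{s'}$
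whenever $s\le s'$.

A \emph{state} is a pair $(Y,s)$ where $Y\subseteq Y^s$ is a system. A statement
holds for \emph{all rich states} if there are a finite set $\Delta$ of demands on $D$
and $E\in\mathscr F$ such that it holds whenever $Y$ meets $\Delta$ and $s\in E$.

A \emph{property} is a relation $\psi\subseteq\Lambda_D\times\bbS$ such that
$\psi(y,s)$ and $s\le s'$ imply $\psi(y,s')$.
\end{definition}

\begin{cruc}\label{induction}
For every $D\in L$, every context for $D$ and every property $\psi$, if (A) then (B),
where:
\begin{enumerate}[(A)]
\item Given $q\in\Lambda_D$ and $E\in\mathscr F$, for all rich states $(Y,s)$ there
are $y\in Y_D$ with $y\ge q$, and $s'\in E$ with $s'\ge s$, such that $\psi(y,s')$.
\item Given a finite set $\Delta$ of demands on $D$ and $E\in\mathscr F$, for all
rich states $(Y,s)$ there are a system $Y'\subseteq Y$ meeting $\Delta$, and
$s'\in E$ with $s'\ge s$, such that $\psi(y,s')$ for every $y\in Y'_D$.
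\end{enumerate}
\end{cruc}

\begin{proof}
We use induction on $D$, for all contexts and properties at once. For $D=\emptyset$
the only system is $\{\emptyset\}$, and (B) is (A). So let $D=D'\cup S$, where
$D'\in L$, $S$ is irreducible and $S\not\subseteq D'$. Assume (A).

For $C\in L$ with $D'\subseteq C\subsetneq D$ we define two contexts for $C$. In
both, the elements are the states $(Z,s)$ of the given context, and the system
attached to $(Z,s)$ is $Z\rest C$. The filter is generated by the sets
\[
\{(Z,s):Z\text{ meets }\Delta\text{ and }s\in E\},
\]
where $E\in\mathscr F$ and $\Delta$ is a finite set of demands on $D$ over $C$. The
two contexts differ in their order:
\begin{itemize}
\item in the \emph{rigid} context, $(Z,s)\le(Z',s')$ iff $Z'=Z$ and $s\le s'$;
\item in the \emph{loose} context, $(Z,s)\le(Z',s')$ iff $Z'\subseteq Z$,
$Z'\rest C=Z\rest C$ and $s\le s'$.
\end{itemize}
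By \ref{frames}(3), if $(Y,(Z,s))$ is rich enough, then $(Z[Y],s)$ is as rich as we
wish. Conversely, if $(Z,s)$ is rich enough, then $(Z\rest C,(Z,s))$ is as rich as we
wish.

For $r\in\Lambda_S$ and $y\in\Lambda_C$, let $\psi_r(y,(Z,s))$ say: if
$y\ge r\rest C$, then some $z\in Z_D$ satisfies $z\supseteq y$, $z\ge r$ and
$\psi(z,s)$.

\smallskip\noindent
$(*)_1$ In the rigid context for $C$, the property $\psi_r$ satisfies (A).

[Why? Let $q\in\Lambda_C$ and a basic filter set, given by $\Delta$ and $E$, be
fixed. We may require that $Z$ meets $\Delta$ and $s\in E$. Suppose first that no
member of $\Lambda_C$ is above both $q$ and $r\rest C$. Then the demand
$(\emptyset,q)$ gives $y\ge q$, and $\psi_r$ holds for it vacuously. Otherwise, by
\ref{labels}(3)(b), some $q'\in\Lambda_D$ is above both $q$ and $r$. Apply (A) for
$\psi$ to $q'$, $E$ and the state $(Z[Y],s)$. We get $z$ and $s'$, and then
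$y=z\rest C$ and $(Z,s')$ are as required.]

\smallskip\noindent
$(*)_2$ Let $F\subseteq\Lambda_S$ be finite, let $\Delta$ be a finite set of demands
on $C$, and let $E\in\mathscr F$. For all rich states $(Z,s)$ there are a system
$Y^*\subseteq Z\rest C$ meeting $\Delta$, and $s'\in E$ with $s'\ge s$, such that
$\psi_r(y,(Z,s'))$ for all $r\in F$ and $y\in Y^*_C$.

[Why? By $(*)_1$ and the induction hypothesis, each $\psi_r$ satisfies (B). Apply
this to the members of $F$ in turn, starting from $(Z\rest C,(Z,s))$. The richness
needed at each step is computed backwards from the last one.]

\smallskip
For $y\in\Lambda_{D'}$, let $\psi'(y,(Z,s))$ say that $\psi(z,s)$ holds for every
$z\in Z_D$ with $z\supseteq y$. This is a property in the loose context for $D'$.

\smallskip\noindent
$(*)_3$ In the loose context for $D'$, the property $\psi'$ satisfies (A).

\smallskip
To prove $(*)_3$, fix $q\in\Lambda_{D'}$, $E\in\mathscr F$ and a finite set $\Delta$
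of demands on $D$ over $D'$. By \ref{frames} we may assume that there is a frame $W$
of subsets of $D$ such that $S\in W$, $D'$ is a union of members of $W$, and each
demand in $\Delta$ has the form $(w^-,r)$ with $w\in W$, $w\not\subseteq D'$ and
$r\in\Lambda_w$. Each member of $W$ is included in $D'$ or in $S$. Hence
\[
C:=\bigcup(W\setminus\{S\})=D'\cup S^-\subsetneq D.
\]

Let $(Y,(Z,s))$ be rich enough; in particular, let $Z$ meet $\Delta$. Apply $(*)_2$,
for this $C$, to the state $(Z[Y],s)$. As $F$ take the $r$ with $(S^-,r)\in\Delta$
and $\dom(r)=S$. As demands take the other members of $\Delta$, together with
$(\emptyset,q)$. We get $Y^*$ and $s'$. Choose $y\in Y^*_{D'}$ with $y\ge q$, and note
that $y\in Y$.

For $w\in W$ with $w\not\subseteq D'$, call $e\in Z_w$ \emph{rejected} if it agrees
with $y$ on $w\cap D'$ and one of the following holds:
\begin{itemize}
\item $w\ne S$ and $e\notin Y^*$;
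\item $w=S$ and $\psi(y\cup e,s')$ fails.
\end{itemize}
Let $Z'$ be the set of members of $Z$ with no rejected restriction. It is a system,
because the members of $W$ are irreducible. Clearly $Z'\rest D'=Z\rest D'$, and
$\psi'(y,(Z',s'))$ holds. It remains to show that $Z'$ meets $\Delta$.

So let $(w^-,r)\in\Delta$ with $\dom(r)=w$, and let $b\in Z'_{w^-}$ satisfy
$b\ge r\rest w^-$. An extension $e\in Z_w$ of $b$ lies in $Z'$ unless $e$ itself is
rejected. Recall that $w\cap D'\subseteq w^-$.

\smallskip\noindent
\underline{Case 1}: $b$ disagrees with $y$ on $w\cap D'$. As $Z$ meets $\Delta$, there
is an extension $e\in Z_w$ of $b$ with $e\ge r$. It is not rejected.

\smallskip\noindent
\underline{Case 2}: $b$ agrees with $y$ on $w\cap D'$. We first check that
$b\in Y^*$. Let $v\in W$ with $v\subsetneq w$. If $v\subseteq D'$, then
$b\rest v=y\rest v\in Y^*$. Otherwise $b\rest v\in Y^*$, because it is not rejected
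and $v\ne S$. Taking the union, $b\in Y^*$.

If $w\ne S$, then $Y^*$ meets the demand, and the extension which it provides is not
rejected. If $w=S$, then $y\cup b\in Y^*_C$. So $\psi_r$ gives $z\in Z_D$ with
$z\supseteq y\cup b$, $z\ge r$ and $\psi(z,s')$. Then $e=z\rest S$ is not rejected.
This proves $(*)_3$.

\smallskip
By the induction hypothesis for $D'$, the property $\psi'$ satisfies (B). Now let
$\Delta$ and $E$ be as in (B) for $\psi$, and take $\Delta_1,\Delta_2$ from
\ref{frames}(3) with $C=D'$. For a rich state $(Z,s)$, apply (B) for $\psi'$ to
$(Z\rest D',(Z,s))$. We get $Y'$ meeting $\Delta_1$, and $(Z',s')$ with $Z'$ meeting
$\Delta_2$ and $s'\in E$, such that $\psi'(y,(Z',s'))$ for all $y\in Y'_{D'}$. Then
$Z'[Y']$ and $s'$ are as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{partition}]
Let $\bar r$ be an $O$-array. Order $K_O$ linearly, and let
$R_k=\bigcup_{l<k}O(k,l)$.

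\smallskip\noindent
$(*)$ A system on $A$ which meets all the demands $(R_k,r_k)$ contains an $O$-array
above $\bar r$.

[Why? Choose its terms $s_k$ in order. The function $\bigcup_{l<k}s_l\rest O(k,l)$ is
in the system, has domain $R_k$ and is above $r_k\rest R_k$. Extend it to
$s_k\ge r_k$.]

\smallskip
Suppose that no $q$ works with $\iota=1$. By $(*)$, for each $q\in\Lambda_A$ there are
finitely many demands such that every system meeting them contains some $y\ge q$ with
$\Gamma(y)=0$. This is (A) of \ref{induction} for $D=A$ and the property
``$\Gamma(y)=0$'', in the context with one point, the proper filter, and the system
$\Lambda$.

By \ref{labels}(3)(b), $\Lambda$ is a system which meets all demands. So by (B), every
finite set of demands is met by a system $Y$ such that $\Gamma$ is constantly $0$ on
$Y_A$. By $(*)$, every $q$ works with $\iota=0$.
\end{proof}

\end{document}
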